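\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amscd,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathcal R}
\newcommand{\HH}{\mathscr H}
\newcommand{\KK}{\mathscr K}
\newcommand{\A}{\mathbf A}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\muhom}{\mu\mathcal Hom}
\newcommand{\Dc}{D_{\rm ctf}}
\newcommand{\Dl}{D_{\rm lc}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\coev}{{\rm coev}}
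\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Local systems, traces, and microlocalization\\ of constructible sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth scheme in characteristic $p>0$. Saito, Xiong and Yang
proved that $\muhom(\F,\F)$ has support $SS(\F)$ and that the trace of its
identity section is the class of $CC(\F)$. We compute the microlocal Hom
itself. To every covector $\omega$ we attach a functor $\M$ from constructible
complexes on $X$ to locally constant complexes on a Milnor ball $B$, and prove
\[
\muhom(\F,\G)_\omega\simeq R\Hom_B(\M(\F),\M(\G))
\]
for all $\F$ and $\G$, compatibly with composition and trace. The rank of
$\M(\F)$ is a local intersection number of $CC(\F)$; for $p\neq2$ it is the
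multiplicity of $CC(\F)$ at $\omega$.

We deduce a stalkwise support theorem, a support estimate for two sheaves, and
a Milnor formula for the traces of all microlocal endomorphisms. At the zero
covector, we obtain a fully faithful embedding of germs of constructible
complexes into locally constant complexes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth scheme of pure dimension $n$ over a field $k$ of
characteristic $p>0$. Beilinson \cite{Be} and Saito \cite{CC} attach to a
constructible complex $\F$ on $X$ a closed conical subset
$SS(\F)\subseteq T^*X$ of dimension $n$ and an integral cycle $CC(\F)$ on it.
Saito, Xiong and Yang \cite{SXY}, continuing \cite{Sa26}, relate both to an
\'etale version of the microlocal Hom of Kashiwara--Schapira \cite{KS}. The
purpose of this article is to compute that complex, for any two sheaves and at
any covector.

As the complex lives on the geometric cotangent bundle, we take $k$
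algebraically closed. Fix a finite local ring $\Lambda$ in which $p$ is
invertible and a non-trivial character
$\psi\colon\mathbf F_p\to\Lambda^\times$. For $\F,\G\in\Dc(X,\Lambda)$, one
specializes $D\F\boxtimes\G$ along the diagonal and applies the Fourier
transform to obtain $\muhom(\F,\G)$ on $T^*X$. There are canonical morphisms
\begin{equation}\label{eq:unit-ev}
\Lambda\xrightarrow{\ 1\ }\muhom(\F,\F)\xrightarrow{\ \ev\ }K_X|_{T^*X}.
\end{equation}
Let $SS_\mu(\F)$ be the support of the middle term and $CC_\mu(\F)$ the class
of the composite with this support. The main results
\cite[Theorems 1.0.1 and 1.0.3]{SXY} are
\begin{equation}\label{eq:SXY}
SS_\mu(\F)=SS(\F),\qquad CC_\mu(\F)=\cl CC(\F).
\end{equation}

Sections of $\muhom$ can be composed (Section \ref{ss:muhom}), so we call a
local section $\alpha$ of $\muhom(\F,\F)$ a microlocal endomorphism. Its image
by $\ev$ is the class of an $n$-cycle $CC_\mu(\alpha)$ with coefficients in
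$\Lambda$, and $CC_\mu(\F)$ is the case $\alpha=1$. Let $\Dl\subseteq\Dc$
denote the complexes with locally constant cohomology sheaves. Our main theorem
identifies the stalks of $\muhom$ together with these structures.

\begin{theorem}[Theorems \ref{thm:comparison}, \ref{thm:isolated} and
\ref{thm:adic}]\label{thm:main}
Let $\omega$ be a closed point of $T^*X$ above $x\in X$. There exist an
algebraically closed extension $k_1$ of $k$, a function $g$ near $x$ on
$X_{k_1}$ with $dg(x)=\omega$, a connected affine $k_1$-scheme $B$, and a
triangulated functor
\[
\M\colon\Dc(X,\Lambda)\longrightarrow\Dl(B,\Lambda)
\]
such that the following hold for all $\F,\G\in\Dc(X,\Lambda)$.

{\rm 1.} There is a functorial isomorphism
\begin{equation}\label{eq:main}
\Theta\colon\muhom(\F,\G)_\omega\xrightarrow{\ \sim\ }R\Hom_B(\M(\F),\M(\G))
\end{equation}
which, on cohomology, preserves identities and composition.

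{\rm 2.} We have $\M(\F)\neq0$ if and only if $\omega\in SS(\F)$. Near
$\omega$, the graph of $dg$ meets $SS(\F)_{k_1}$ at most in $\omega$, and
\begin{equation}\label{eq:main-rank}
\rank\M(\F)=(CC(\F),dg)_\omega\quad\text{in }\mathbf Z.
\end{equation}

{\rm 3.} For every $\alpha\in\mathcal H^0\muhom(\F,\F)_\omega$,
\begin{equation}\label{eq:main-trace}
\Tr\Theta(\alpha)=(CC_\mu(\alpha),dg)_\omega\quad\text{in }\Lambda.
\end{equation}

{\rm 4.} If $\Lambda$ is a field and $\F,\G$ are perverse, then $\M(\F)$ and
$\M(\G)$ are representations of $\pi=\pi_1(B)$, and
\[
\mathcal H^i\muhom(\F,\G)_\omega\simeq
{\rm H}^i\bigl(\pi,\Hom_\Lambda(\M(\F),\M(\G))\bigr).
\]

If $p\neq2$, the intersection numbers in \eqref{eq:main-rank} and
\eqref{eq:main-trace} are the multiplicities of the two cycles at $\omega$.
The same statements are true with coefficients in a finite extension of
$\mathbf Q_\ell$.
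\end{theorem}

No condition is imposed on $\omega$. It may be a singular point of the singular
support, and it may be zero. Non-closed points are covered by enlarging $k$.
The theorem has the following consequences, which include \eqref{eq:SXY}.

\begin{corollary}[Corollaries \ref{cor:support}, \ref{cor:germs} and
\ref{cor:generic}]\label{cor:intro}
{\rm 1.} The support of $\muhom(\F,\G)$ is contained in $SS(\F)\cap SS(\G)$.
The germ of the identity section of $\muhom(\F,\F)$ is non-zero at every point
of $SS(\F)$.

{\rm 2.} For $\omega=0$, the functor $\M$ embeds the category
$\Dc(X_{(x)},\Lambda)$ of germs at $x$ fully faithfully into $\Dl(B,\Lambda)$.

{\rm 3.} We have $CC_\mu(1)=CC(\F)\otimes1$. If $\Lambda$ is a field, then at
the generic point of each component of $SS(\F)$ the pairing
$(\alpha,\beta)\mapsto CC_\mu(\beta\circ\alpha)$ is perfect.
\end{corollary}

The inclusion in 1 can be strict (Example \ref{ex:AS}), so the first equality
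of \eqref{eq:SXY} does not extend literally to two sheaves. By 3, microlocal
traces detect a component of $SS(\F)$ even when its multiplicity vanishes in
$\Lambda$.

The formula \eqref{eq:main-trace} is the isolated case of a formula valid for
every function $f$ on $X$. Let $\Psi$ denote nearby cycles at $u=0$ and put
\[
N_f(\F)=\Psi\bigl(\F\otimes\LL_\psi(f/u)\bigr)\in\Dc(X,\Lambda).
\]
This complex is supported on $Z=(df)^{-1}SS(\F)$.

\begin{theorem}[Proposition \ref{pr:action} and Theorem \ref{thm:trace}]
\label{thm:main2}
For every function $f$ on $X$, there is a morphism
\[
r_f\colon(df)^*\muhom(\F,\G)\longrightarrow\cHom(N_f(\F),N_f(\G))
\]
preserving identities and composition. For a microlocal endomorphism $\alpha$
of $\F$ defined near the graph of $df$, the characteristic class of the
endomorphism $r_f(\alpha)$ of $N_f(\F)$ is
$\cl\bigl((df)^!CC_\mu(\alpha)\bigr)\in{\rm H}^0_Z(X,K_X)$.
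\end{theorem}

Let us indicate how Theorem \ref{thm:main} is proved. Choose \'etale
coordinates $x_1,\dots,x_n$ and a general polynomial $f$ in them. The family of
functions $\phi=f+\sum\xi_ix_i$ is parametrized by $W=\A^n$, and its
differential identifies $X\times W$ with $T^*X$. The scheme $B$ is the Milnor
fiber of $W\times\A^1\to\A^1$, and $\M(\F)$ is the local direct image of
$\F\otimes\LL_\psi(\phi/u)$ by $X\times W\times\A^1\to W\times\A^1$. For
general $f$, the projection $SS(\F)\to W$ is quasi-finite. This implies that
$\M(\F)$ is locally constant, and Laumon's local Fourier transform gives its
rank.

A blow-up along the diagonal shows that $\muhom(\F,\G)$ is the complex of
nearby cycles of
\[
(D\F\boxtimes\G)\otimes\LL_\psi\bigl((\phi(y,\xi)-\phi(x,\xi))/u\bigr).
\]
We compute its stalk by integrating first over $(x,y)$ and then over $B$. The
first integral is $\M(\F)^\vee\otimes\M(\G)$. By local constancy, the K\"unneth
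formula and the duality needed here can be tested at a single point of $B$,
where they are Gabber's theorems on ordinary nearby cycles. The trace is
computed at the same point. We use the theorems of \cite{Be} and \cite{CC}, but
not the equalities \eqref{eq:SXY}. The functor $\M$ depends on the choices, and
we do not determine its essential image.

Section \ref{s:nearby} collects the results on nearby cycles and constructs
$r_f$. In Section \ref{s:local} we define $\M$, prove \eqref{eq:main} in a
sheaf-theoretic form, and derive the statements on supports. Section
\ref{s:trace} contains the trace formulas, the end of the proof of Theorem
\ref{thm:main}, the case of curves, and the passage to $\ell$-adic
coefficients.

Several ingredients come from earlier work. Twisting by $\LL_\psi(f/u)$ is
Laumon's method of stationary phase \cite{La}. Abe \cite{Abe} uses this
deformation to construct characteristic cycles, and the rank formula in Lemma
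\ref{lm:rank} is the comparison with the Milnor formula that he deduces from
Laumon's computation. Takeuchi \cite{Ta} studies local Fourier transforms of
vanishing cycles in families in order to prove the continuity of local epsilon
factors; the local constancy in Proposition \ref{pr:M} is of the same kind.
Over $\mathbf C$, Kinjo and Schefers express microlocalization through
vanishing cycles (see \cite{Sch}), and Proposition \ref{pr:theta} is a variant
with an Artin--Schreier kernel. Our use of the deformation of $X\times X$ as a
groupoid follows \cite[Proposition 2.3.11]{SXY}. The analytic model for $\M$ is
the FBI transform \cite{Sj}. The problem of finding a microlocal stalk in
characteristic $p$ is discussed by Zhou \cite{Zh}, who studies the dependence
of vanishing cycles on the test function.

\subsection*{Notation and Conventions}

\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic $p>0$. Apart from
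strict localizations and their base changes, schemes are separated and of
finite type over the base field. The scheme $X$ is smooth of pure dimension
$n$, with diagonal $\delta$, tangent bundle $e\colon TX\to X$ and dualizing
complex $K_X=\Lambda(n)[2n]$. Verdier duality is written $D$.

\item Until Section \ref{ss:adic}, $\Lambda$ is a finite local ring with
residue field $\Lambda_0$ of characteristic $\ell\neq p$. The Artin--Schreier
sheaf of a function $f$ is $\LL(f)=f^*\LL_\psi$. The rank of a perfect complex
is the Euler characteristic of its reduction to $\Lambda_0$.

\item Functors on complexes are derived, and evident pull-backs are omitted. We
abbreviate ``universally locally acyclic'' to ULA.

\item Let $S$ be the strict henselization of $\A^1=\Spec k[u]$ at $0$, and
$\bar\eta$ a separable closure of its generic point. For $Y$ over $\A^1$ with
special fiber $Y_0$, the nearby cycles functor is
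$\Psi=\Psi_Y\colon\Dc(Y_{\bar\eta},\Lambda)\to\Dc(Y_0,\Lambda)$. We forget the
Galois action on $\muhom$.

\item The formation of $\Psi$, and hence of $\muhom$, commutes with extension
of the algebraically closed base field, as does that of $SS$ and $CC$.
Moreover, $\F$ and $\F\otimes\Lambda_0$ have the same $SS$ and $CC$. We cite
\cite{CC} with its published numbering.
\end{enumerate}

\section{Nearby cycles and Fourier transforms}\label{s:nearby}

\subsection{Complements on nearby cycles}

We begin with two known results.

\begin{proposition}\label{pr:known}
{\rm 1. (\cite[Th\'eor\`eme 2.4.4]{KL}, see also
\cite[Proposition 2.1.4]{SXY}).} The projection
$\Spec k[t,u]\to\Spec k[u]$ is ULA relatively to the extension by zero of
$\LL(t/u)$.

{\rm 2. (\cite[Proposition 6.1]{Or}, \cite[Lemma 2.6, Proposition 2.8,
Corollary 2.9]{CC}).} Let $h\colon Y\to T$ be ULA relatively to
$\mathcal A\in\Dc(Y,\Lambda)$ outside a closed subset $\Sigma$ quasi-finite
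over $T$. For a geometric point $y$ of $Y$ above $t$, let
$h_{(y)}\colon Y_{(y)}\to T_{(t)}$ be the morphism of strict localizations.
Then $h_{(y)*}\mathcal A$ is constructible of finite Tor-dimension. Its
formation commutes with every base change $T'\to T$ and with change of
coefficients. Its cohomology sheaves are locally constant outside the image of
$\Sigma\times_YY_{(y)}$.
\end{proposition}

\begin{lemma}\label{lm:ULA}
Let $h\colon Y\to Y'$ be ULA relatively to $\K\in\Dc(Y,\Lambda)$.

{\rm 1.} If $h$ is a morphism over $\A^1$ and
$\N\in\Dc(Y'_{\bar\eta},\Lambda)$, then
$\K|_{Y_0}\otimes h_0^*\Psi\N\to\Psi(\K\otimes h^*\N)$ is an isomorphism.

{\rm 2.} If $Y'\to T$ is ULA relatively to $\N\in\Dc(Y',\Lambda)$, then
$Y\to T$ is ULA relatively to $\K\otimes h^*\N$.
\end{lemma}

\begin{proof}
Let $a\colon V\to Y'$ be of finite type, with base change $a_Y$, and let $\N$
be a constructible complex on $V$. By \cite[Proposition 2.2]{LZ}, the morphism
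$\K\otimes h^*a_*\N\to a_{Y*}(\K\otimes\N)$ is an isomorphism. This remains
true after any noetherian base change of $Y'$. By passage to the limit, it also
holds if $V$ is a filtered limit of schemes of finite type with affine
transition maps.

For 1, take $a\colon Y'_{\bar\eta}\to Y'_S$. For 2, let $y$ be a geometric
point of $Y$ above $s\in T$, and $t$ an algebraic geometric point of $T_{(s)}$.
Take $a\colon Y'\times_Tt\to Y'\times_TT_{(s)}$. The stalk at $y$ gives
\[
\Gamma(Y_{(y)}\times_{T_{(s)}}t,\K\otimes h^*\N)\simeq
\K_y\otimes\Gamma(Y'_{(h(y))}\times_{T_{(s)}}t,\N)\simeq\K_y\otimes\N_{h(y)}.
\]
This proves local acyclicity. It is universal because the hypotheses are stable
under base change in $T$.
\end{proof}

We shall check compatibilities by means of cohomological correspondences.
Consider pairs $(Y,\PP)$ with $Y$ over $\A^1$ and
$\PP\in\Dc(Y_{\bar\eta},\Lambda)$, with the product
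$(Y,\PP)\otimes(Y',\PP')=(Y\times_{\A^1}Y',\PP\boxtimes\PP')$. A correspondence
from $(Y,\PP)$ to $(Y',\PP')$ consists of morphisms
$Y\xleftarrow{c}C\xrightarrow{c'}Y'$ over $\A^1$, called its support, and a
morphism $c^*\PP\to c'^!\PP'$ on $C_{\bar\eta}$. The support of a composite is
the fiber product of the supports. On special fibers we get the correspondence
\[
c_0^*\Psi\PP\to\Psi c^*\PP\to\Psi c'^!\PP'\to c_0'^!\Psi\PP'.
\]
The last arrow is adjoint to the base change morphism
$\gamma\colon c'_{0!}\Psi\to\Psi c'_!$, which is an isomorphism when $c'$ is
proper.

On any scheme over a field, put
$\HH(\PP,\PP')=D\PP\boxtimes\PP'\simeq\cHom({\rm pr}_1^*\PP,{\rm pr}_2^!\PP')$,
so that $\delta^!\HH(\PP,\PP')=\cHom(\PP,\PP')$. The identity and the
evaluation pairing define
\[
\delta_*\Lambda\xrightarrow{\coev}\HH(\PP,\PP)\xrightarrow{\ev}\delta_*K.
\]
We write ${\rm tr}=\delta^!(\ev)\colon\cHom(\PP,\PP)\to K$.

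\begin{proposition}[{\cite[Section 3]{LZ}}; the isomorphisms are Gabber's,
{\cite[4.2, 4.7]{Il}}]\label{pr:LZ}
The functor $\Psi$ is symmetric monoidal on correspondences. Explicitly:

{\rm 1.} The K\"unneth morphism
$\Psi\PP\boxtimes\Psi\PP'\to\Psi(\PP\boxtimes\PP')$ is an isomorphism, and
$\Psi$ preserves composites and products of correspondences.

{\rm 2.} The pairing $\Psi(\ev)$ identifies $\Psi D\PP$ with $D\Psi\PP$. Under
the resulting isomorphism $\Psi\HH(\PP,\PP)\simeq\HH(\Psi\PP,\Psi\PP)$, we have
$\Psi(\coev)=\coev$ and $\Psi(\ev)=\ev$.
\end{proposition}

In particular, two composites which have the same support over $\A^1$ and agree
on the generic fiber induce the same morphism of nearby cycles.

\subsection{The microlocal Hom}\label{ss:muhom}

Let $I$ be the ideal of the diagonal of $X$, and let
\[
q\colon G=\Spec\mathcal O_{X\times X}[u,I/u]\longrightarrow
X\times X\times\A^1
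\]
be the deformation to the normal bundle. The morphism $q$ is an isomorphism
over $u\neq0$, and $G_0=TX$. For a function $f$ on $X$, put
$\tilde f(x,y)=f(y)-f(x)$. Then $\tilde f/u$ is regular on $G$, and its
restriction to $TX$ is $df$.

The Fourier transform from $TX$ to $T^*X$ is
$F_\psi(\N)={\rm pr}_{2!}({\rm pr}_1^*\N\otimes\LL(\langle\ ,\ \rangle))$. For
$\KK\in\Dc(X\times X,\Lambda)$, put $\mu(\KK)=F_\psi\Psi_G(\KK)$. As in
\cite{SXY}, we define
\[
\muhom(\F,\G)=\mu(\HH(\F,\G)).
\]
Since $\mu(\delta_*\N)$ is the pull-back of $\N$ to $T^*X$, applying $\mu$ to
$\coev$ and $\ev$ gives \eqref{eq:unit-ev}.

We define composition as in \cite[Section 4.4]{KS}. The groupoid law
$((x,y),(y,z))\mapsto(x,z)$ extends to
\[
G^{(2)}=G\times_{X\times\A^1}G\longrightarrow G,
\]
because $\tilde f(x,z)/u=\tilde f(x,y)/u+\tilde f(y,z)/u$. On the special
fiber it is the addition of $TX$. The pairing $\G\otimes D\G\to K_X$ in the
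variable $y$ is a correspondence
\begin{equation}\label{eq:comp}
(G,\HH(\F,\G))\otimes(G,\HH(\G,\G'))\longrightarrow(G,\HH(\F,\G'))
\end{equation}
with support $G^{(2)}$. Its nearby cycles map the convolution of
$\Psi_G\HH(\F,\G)$ and $\Psi_G\HH(\G,\G')$ to $\Psi_G\HH(\F,\G')$. The Fourier
transform takes convolution to tensor product
\cite[Proposition 1.2.2.7]{La}, and we obtain
\[
\muhom(\F,\G)\otimes\muhom(\G,\G')\to\muhom(\F,\G'),\qquad
\alpha\otimes\beta\mapsto\beta\circ\alpha.
\]
The morphism $\coev$ is a correspondence supported on the unit section of $G$,
and it is a unit for \eqref{eq:comp}. By Proposition \ref{pr:LZ}.1, the section
$1$ is therefore a unit for composition.

\subsection{The action on twisted nearby cycles}

Let $W$ be a smooth scheme and put $T=W\times\A^1$. For a complex $\K$ on a
scheme $Y$ and a function $\varphi$ on $Y\times W$, we write
\[
\K^\varphi=\K\otimes\LL(\varphi/u),
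\]
a complex on the locus $u\neq0$ of $Y\times T$. If $W$ is a point, we put
$N_\varphi(\K)=\Psi(\K^\varphi)$.

Let $\varphi$ be a function on $X\times W$, and let
$d\varphi\colon X\times W\to T^*X$ be its differential along $X$. Put
$\tilde\varphi(x,y,\xi)=\varphi(y,\xi)-\varphi(x,\xi)$ and
$\iota=\delta\times1_W$. The sheaf $\LL(\tilde\varphi/u)$ is locally constant
on all of $G\times W$. Hence, for $\KK\in\Dc(X\times X,\Lambda)$,
\begin{equation}\label{eq:PsiG}
\Psi_{G\times W}(\KK^{\tilde\varphi})=
\Psi_G(\KK)\otimes\LL(\langle\ ,d\varphi\rangle)\quad\text{on }TX\times W.
\end{equation}
By proper base change, its image by $(e\times1)_!$ is $(d\varphi)^*\mu(\KK)$.
The special fiber of $q\times1_W$ is $\iota\circ(e\times1)$. Thus the morphism
$\gamma$ for $q\times1_W$ takes the form
\begin{equation}\label{eq:theta}
\theta_\varphi\colon\iota_*(d\varphi)^*\mu(\KK)\longrightarrow
\Psi_{X\times X\times T}(\KK^{\tilde\varphi}).
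\end{equation}
Like $\gamma$, it is functorial in $\KK$ and commutes with the pull-back
morphisms for a change of $W$ or of the base field. For $\KK=\delta_*\N$ it is
the identity of $\iota_*\N$. Indeed, the unit section of $G$ maps
isomorphically to $\delta(X)\times\A^1$, and $\tilde\varphi/u$ vanishes on it.

Now let $W$ be a point and $f$ a function on $X$. We have
$\HH(\F,\G)^{\tilde f}=\HH(\F^f,\G^f)$. By Proposition \ref{pr:LZ}, the target
of $\theta_f$ for $\KK=\HH(\F,\G)$ is $\HH(N_f(\F),N_f(\G))$. Applying
$\delta^!$, we define
\begin{equation}\label{eq:r}
r_f\colon(df)^*\muhom(\F,\G)\longrightarrow\cHom(N_f(\F),N_f(\G)).
\end{equation}

\begin{proposition}\label{pr:action}
The morphism $r_f$ sends $1$ to the identity and preserves composition. For
$\F=\G$, we have ${\rm tr}\circ r_f=(df)^*\ev$.
\end{proposition}

\begin{proof}
Twisting the morphisms $\coev$ and $\ev$ of $\F$ by $\LL(\tilde f/u)$ gives
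those of $\F^f$. The functoriality of $\theta_f$ and Proposition
\ref{pr:LZ}.2 give a commutative diagram
\[
\begin{CD}
\delta_*\Lambda@>1>>\delta_*(df)^*\muhom(\F,\F)@>{\ev}>>\delta_*K_X\\
@|@VV{\theta_f}V@|\\
\delta_*\Lambda@>{\coev}>>\HH(N_f(\F),N_f(\F))@>{\ev}>>\delta_*K_X.
\end{CD}
\]
Applying $\delta^!$ proves the first and the last assertions.

Let $c_G$ be the correspondence \eqref{eq:comp} for $\F^f,\G^f,\G'^f$. Let
$c_X$ be the analogous one for $X\times X\times\A^1$, with support
$X^3\times\A^1$. Regard $q$ as a correspondence which is the identity on the
generic fiber, so that $\Psi(q)$ is given by $\theta_f$. Both $q\circ c_G$ and
$c_X\circ(q\otimes q)$ have support $G^{(2)}$, and they agree on the generic
fiber. Hence $\theta_f$ carries composition in $(df)^*\muhom$ to $\Psi(c_X)$.
By Proposition \ref{pr:LZ}, the latter is the evaluation pairing of $N_f(\G)$
in the middle variable, which induces the usual composition on
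$\delta^!\HH=\cHom$.
\end{proof}

\subsection{The Fourier transform as nearby cycles}

\begin{definition}\label{df:chart}
A \emph{chart} on $X$ consists of an \'etale morphism
$(x_1,\dots,x_n)\colon X\to\A^n$ and a function $f$ on $X$. Given a chart, put
\[
W=\Spec k[\xi_1,\dots,\xi_n],\qquad\phi=f+\sum_i\xi_ix_i.
\]
We identify $X\times W$ with $T^*X$ by the isomorphism $d\phi$, and write
$\rho\colon T^*X\to W$ for the projection. The fiber of $\rho$ at $w$ is the
graph of $d\phi_w$, where $\phi_w=f+\sum w_ix_i$.
\end{definition}

\begin{proposition}\label{pr:theta}
For a chart on $X$ and $\KK\in\Dc(X\times X,\Lambda)$, the morphism
$\theta_\phi\colon\iota_*\mu(\KK)\to\Psi(\KK^{\tilde\phi})$ is an isomorphism
on a neighborhood of $\iota(T^*X)$.
\end{proposition}

\begin{proof}
The diagonal is open and closed in $X\times_{\A^n}X$. Let $Y\subseteq X\times X$
be the complement of the other components. On $Y$, the functions $\tilde x_i$
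generate $I$. Replace $G$ by its part above $Y$, which contains $G_0$. Let
$\bar G$ be the blow-up of $Y\times\A^1$ at the ideal
$(\tilde x_1,\dots,\tilde x_n,u)$. Then $G$ is the inverse image of $\A^n$ under
$[\tilde x_1:\dots:\tilde x_n:u]\colon\bar G\to\mathbf P^n$, and the
coordinates of this $\A^n$ pull back to $v_i=\tilde x_i/u$.

Let $\bar\LL$ be the extension by zero of $\LL(\sum\xi_iv_i)$ to
$\mathbf P^n\times W$. We claim that $\mathbf P^n\times W\to\mathbf P^n$ is ULA
relatively to $\bar\LL$. This is clear above $\A^n$. Near a point at infinity,
after renumbering, we can use the coordinates $\tau=1/v_1$ and $a_i=v_i/v_1$
for $i\geq2$. Then $\sum\xi_iv_i=t/\tau$, where $t=\xi_1+\sum_{i\geq2}a_i\xi_i$
is part of a system of relative coordinates. So the claim follows from
Proposition \ref{pr:known}.1 by base change and smooth pull-back.

Apply Lemma \ref{lm:ULA}.1 to $\bar G\times W\to\bar G$, to the pull-back of
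$\bar\LL$, and to $\N=\KK^{\tilde f}$. We obtain
\[
\Psi_{\bar G\times W}(\KK^{\tilde\phi})\simeq
\bar\LL\otimes\Psi_{\bar G}(\KK^{\tilde f}),
\]
which vanishes outside $G_0\times W$. Thus $\gamma$ is an isomorphism for the
open immersion $G\times W\to\bar G\times W$. It is also an isomorphism for the
proper morphism $\bar G\times W\to Y\times T$. The composite of the two is
$\theta_\phi$.
\end{proof}

\section{Singular supports and local systems}\label{s:local}

\subsection{Construction}

Let $W$ be smooth and $T=W\times\A^1$. Let $w\in W(k')$ be a geometric point,
with $k'$ algebraically closed. We view it as a point of $T$ with $u=0$, and
define the \emph{Milnor ball}
\[
B_w=T_{(w)}\times_S\bar\eta.
\]
It is affine, and it is connected because smooth morphisms are locally acyclic.
Let $S'$ and $\bar\eta'$ be the analogues of $S$ and $\bar\eta$ over $k'$, with
$\bar\eta'$ above $\bar\eta$. The morphism $(w,u)\colon\A^1_{k'}\to T$ induces
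$S'\to T_{(w)}$, and hence a base point $b\colon\bar\eta'\to B_w$.

Let $Y$ be smooth, $\K\in\Dc(Y,\Lambda)$, and $\varphi$ a function on
$Y\times W$. Let $h\colon Y\times T\to T$ be the projection, and $\mathcal A$
the extension by zero of $\K^\varphi$ to $Y\times T$. For
$z=(y,w)\in(Y\times W)(k')$, put
\begin{equation}\label{eq:defM}
\M_{\varphi,z}(\K)=(h_{(z)*}\mathcal A)|_{B_w}.
\end{equation}
Since $B_w\to T_{(w)}$ is pro-\'etale, this is also the direct image of
$\K^\varphi$ by $(Y\times T)_{(z)}\times_S\bar\eta\to B_w$. In particular,
\begin{equation}\label{eq:GammaM}
\Gamma(B_w,\M_{\varphi,z}(\K))=\Psi(\K^\varphi)_z.
\end{equation}

\begin{proposition}\label{pr:M}
Let $Z=(d\varphi)^{-1}SS(\K)\subseteq Y\times W$.

{\rm 1.} The morphism $h$ is ULA relatively to $\mathcal A$ outside
$Z\times\{0\}$, and $\Psi(\K^\varphi)$ is supported on $Z$.

{\rm 2.} Suppose that $z\notin Z$ or that $Z\to W$ is quasi-finite at $z$. Then
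$\M_{\varphi,z}(\K)$ belongs to $\Dl(B_w,\Lambda)$, and
\begin{equation}\label{eq:stalkb}
\M_{\varphi,z}(\K)_b=N_{\varphi_w}(\K_{k'})_y.
\end{equation}
The restriction from \eqref{eq:GammaM} to \eqref{eq:stalkb} is the pull-back
morphism on nearby cycles defined by $w$.

{\rm 3.} Under the same assumption, the base change morphism
\[
\Psi(\M_{\varphi,z}(\K))\longrightarrow(h_0)_{(z)*}\Psi(\K^\varphi)
\]
on $W_{(w)}$ is an isomorphism.
\end{proposition}

\begin{proof}
1. Over $u\neq0$, the complex $\mathcal A$ is the tensor product of a constant
family with a locally constant sheaf, so $h$ is ULA there.

Let $U$ be the complement of $Z$, and consider
$(\varphi,{\rm pr}_W)\colon U\to\A^1\times W$. A covector on the target pulls
back to a covector whose component along $Y$ is $a\,d\varphi$ for a scalar $a$.
If this pull-back lies in $SS(\K)\times T^*_WW$, then $a=0$, because $SS(\K)$
is conical and we are outside $Z$. The component along $W$ then shows that the
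original covector is zero. Hence the pair $Y\leftarrow U\to\A^1\times W$ is
$SS(\K)$-transversal, and $U\to\A^1\times W$ is ULA relatively to $\K$
(\cite[1.3]{Be}, \cite[Lemma 4.2]{CC}). Its base change
$U\times\A^1\to\A^1\times T$ is also ULA. By Proposition \ref{pr:known}.1 and
Lemma \ref{lm:ULA}.2, the morphism $U\times\A^1\to T$ is ULA relatively to
$\mathcal A$. Composing with the smooth morphism $T\to\A^1$, we find
$\Psi(\K^\varphi)|_U=\mathcal A|_{U\times\{0\}}=0$.

2. The quasi-finite locus of $Z\to W$ is open. So Proposition \ref{pr:known}.2
applies near $z$, with $\Sigma=Z\times\{0\}$. The image of $\Sigma$ lies in
$u=0$, which gives local constancy on $B_w$. Base change by $\A^1_{k'}\to T$
gives \eqref{eq:stalkb}. The two morphisms in the last assertion are both
induced by
\[
(Y_{k'}\times\A^1)_{(y,0)}\times_{S'}\bar\eta'\longrightarrow
(Y\times T)_{(z)}\times_S\bar\eta.
\]

3. Let $S_1$ be the normalization of $S$ in a finite subextension of
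$\bar\eta$. The base change $h_1$ of $h_{(z)}$ to $S_1$ is again a morphism of
strict localizations. Write $i$ and $j$ for the inclusions of special and
generic fibers. Since $\mathcal A$ vanishes on the special fiber, the base
change statement in Proposition \ref{pr:known}.2 gives
$i^*h_{1*}j_!\K^\varphi=0$. The triangle $j_!\to j_*\to i_*i^*j_*$ then yields
\[
i^*j_*h_{1*}\K^\varphi=i^*h_{1*}j_*\K^\varphi\xrightarrow{\ \sim\ }
(h_0)_{(z)*}i^*j_*\K^\varphi.
\]
We conclude by taking the limit over $S_1$.
\end{proof}

Next we compute the stalk \eqref{eq:stalkb}. For a representation $V$ of the
inertia group at $t=0$, Laumon's local Fourier transform is given by
\[
\mathfrak F(V)[-1]=\Psi(j_!V\otimes\LL(t/u))_0.
\]
For $\ell$-adic $V$, it is a representation of rank $\rank V+{\rm Sw}\,V$ and
Swan conductor ${\rm Sw}\,V$, and it is irreducible if $V$ is
\cite[2.4.2, Th\'eor\`eme 2.4.3]{La}. The rank formula also holds for finite
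coefficient fields. Indeed, both sides are additive and unchanged by reduction
of a lattice, and by Brauer's theorem every modular representation of a finite
group lifts virtually to characteristic $0$.

\begin{lemma}\label{lm:rank}
Let $g$ be a function on $X$ and $x$ a closed point such that
$(dg)^{-1}SS(\F)\subseteq\{x\}$ near $x$. Put $\omega=dg(x)$.

{\rm 1.} We have $\rank N_g(\F)_x=(CC(\F),dg)_\omega$.

{\rm 2.} If $\Lambda$ is a field and $\F$ is perverse, then $N_g(\F)_x$ is
concentrated in degree $0$.

{\rm 3.} We have $N_g(\F)_x\neq0$ if and only if $\omega\in SS(\F)$.
\end{lemma}

\begin{proof}
By reduction to $\Lambda_0$, we may assume that $\Lambda$ is a field. We may
also assume $g(x)=0$, since $\LL(c/u)$ is constant on $\bar\eta$ for $c\in k$.

1. Near $x$, the morphism $g$ is ULA outside $x$. By Proposition
\ref{pr:known}.2, the complex $\PP=g_{(x)*}\F$ is constructible and commutes
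with the base change $\Spec k[t,u]\to\Spec k[t]$. The projection formula gives
$N_g(\F)_x=\Psi(\PP\otimes\LL(t/u))_0$. There is a triangle
$\F_x\to\PP\to j_!\Phi$, in which the first term is constant and
$\Phi=\Phi_x(\F,g)$ is the complex of vanishing cycles. The constant term
contributes zero by Proposition \ref{pr:known}.1. Hence
\begin{equation}\label{eq:laumon}
N_g(\F)_x\simeq\mathfrak F(\Phi_x(\F,g))[-1].
\end{equation}
Its rank is $-\dim{\rm tot}\,\Phi_x(\F,g)$. This equals $(CC(\F),dg)_\omega$ by
the Milnor formula \cite[Theorems 5.9 and 5.18]{CC}.

2. The functor $N_g$ is perverse $t$-exact \cite[Corollaire 4.5]{Il}. By
Proposition \ref{pr:M}.1, the complex $N_g(\F)$ is supported at $x$ near $x$.

3. The set $SS(\F)$ is the union of the $SS({}^p{\rm H}^i\F)$
\cite[Theorem 1.4]{Be}. By 2, we have
${\rm H}^i(N_g(\F)_x)=N_g({}^p{\rm H}^i\F)_x$, so we may assume that $\F$ is
perverse. Then $CC(\F)$ is effective with support $SS(\F)$
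\cite[Proposition 5.14]{CC}. Thus $(CC(\F),dg)_\omega>0$ exactly when
$\omega\in SS(\F)$, and we apply 1 and 2.
\end{proof}

\begin{definition}\label{df:M}
Fix a chart on $X$ and a geometric point $\omega=(x,w)\in T^*X(k')$. The chart
is \emph{adapted} to $\F$ at $\omega$ if $\omega\notin SS(\F)$ or if
$\rho\colon SS(\F)\to W$ is quasi-finite at $\omega$. In this case we put
\[
B=B_w,\qquad g=\phi_w,\qquad\M(\F)=\M_{\phi,\omega}(\F)\in\Dl(B,\Lambda).
\]
\end{definition}

By \eqref{eq:stalkb}, we have $\M(\F)_b=N_g(\F_{k'})_x$, and Lemma
\ref{lm:rank} applies to this stalk.

\subsection{The comparison isomorphism}

\begin{theorem}\label{thm:comparison}
Let $\omega=(x,w)$ be a geometric point of $T^*X$, and fix a chart adapted to
$\F$ and $\G$ at $\omega$. There is an isomorphism
\begin{equation}\label{eq:sheaf}
\rho_{(\omega)*}\muhom(\F,\G)\xrightarrow{\ \sim\ }\Psi\cHom(\M(\F),\M(\G))
\end{equation}
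on $W_{(w)}$, functorial in $\F$ and $\G$. The induced isomorphism on global
sections
\[
\Theta\colon\muhom(\F,\G)_\omega\xrightarrow{\ \sim\ }R\Hom_B(\M(\F),\M(\G))
\]
has the following properties.

{\rm 1.} For $\F=\G$, we have $\Theta(1)={\rm id}$.

{\rm 2.} The composite of $\Theta$ with restriction to $b$ is the stalk of
$r_g$ at $x$.

{\rm 3.} Suppose that the chart is also adapted to $\G'$. For classes
$\alpha\in\mathcal H^i\muhom(\F,\G)_\omega$ and
$\beta\in\mathcal H^j\muhom(\G,\G')_\omega$, we have
$\Theta(\beta\circ\alpha)=\Theta(\beta)\circ\Theta(\alpha)$.
\end{theorem}

\begin{proof}
\emph{The K\"unneth formula.} We have $SS(D\F)=SS(\F)$
\cite[Corollary 4.9]{CC} and
$SS(D\F\boxtimes\G)\subseteq SS(\F)\times SS(\G)$ \cite[Theorem 2.2]{prod}.
These sets are stable under multiplication by $-1$. Hence the subset $Z$ of
Proposition \ref{pr:M} for $(D\F,-\phi)$ is $SS(\F)$, and the subset for
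$(\HH(\F,\G),\tilde\phi)$ is contained in $SS(\F)\times_WSS(\G)$. It follows
that $\M'(\F)=\M_{-\phi,\omega}(D\F)$ and
$\M_{\tilde\phi,\iota(\omega)}(\HH(\F,\G))$ are locally constant. Pull-back and
cup product define
\begin{equation}\label{eq:kunneth}
\M'(\F)\otimes\M(\G)\longrightarrow
\M_{\tilde\phi,\iota(\omega)}(\HH(\F,\G)).
\end{equation}
By \eqref{eq:stalkb}, its stalk at $b$ is the stalk at $(x,x)$ of the
K\"unneth morphism $N_{-g}(D\F)\boxtimes N_g(\G)\to N_{\tilde g}(\HH(\F,\G))$
over $k'$. This is an isomorphism by Proposition \ref{pr:LZ}.1. As $B$ is
connected, \eqref{eq:kunneth} is an isomorphism.

Combining it with Proposition \ref{pr:theta} and Proposition \ref{pr:M}.3, we
obtain a functorial isomorphism
\begin{equation}\label{eq:Thetaprime}
\Theta'\colon\rho_{(\omega)*}\muhom(\F,\G)\xrightarrow{\ \sim\ }
\Psi(\M'(\F)\otimes\M(\G)).
\end{equation}
Its global sections are
$\muhom(\F,\G)_\omega\simeq\Gamma(B,\M'(\F)\otimes\M(\G))$.

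\medskip
\emph{Duality.} Near $x$, the complexes $N_g(\F)$ and $N_g(\G)$ on $X_{k'}$ are
supported at $x$. Proposition \ref{pr:LZ}.2 therefore gives
\begin{equation}\label{eq:dualb}
\M'(\F)_b=(DN_g(\F))_x=\M(\F)_b^\vee.
\end{equation}
Near $(x,x)$, the complex $\HH(N_g(\F),N_g(\G))$ is supported at that point,
with stalk $R\Hom(\M(\F)_b,\M(\G)_b)$. By Proposition \ref{pr:M}.2 and the
compatibility of \eqref{eq:theta} with pull-back, $\Theta'$ followed by
restriction to $b$ is the stalk of $\theta_g$ at $(x,x)$. This is the stalk of
$r_g$ at $x$.

Take $\G=\F$. The class $\Theta'(1)\in{\rm H}^0(B,\M'(\F)\otimes\M(\F))$
defines a morphism
\[
c_\F\colon\M(\F)^\vee\longrightarrow\M'(\F).
\]
By Proposition \ref{pr:action}, we have $r_g(1)={\rm id}$, so the stalk of
$c_\F$ at $b$ is the identification \eqref{eq:dualb}. Both complexes are
locally constant, and thus $c_\F$ is an isomorphism. It is functorial in $\F$,
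because $(1\boxtimes a)\circ\coev=(Da\boxtimes1)\circ\coev$ for every morphism
$a$ of complexes on $X$. We define \eqref{eq:sheaf} to be
$\Psi(c_\F^{-1}\otimes1)\circ\Theta'$. Assertions 1 and 2 hold by construction.

\medskip
\emph{Composition.} After shifting $\G$ and $\G'$, we may assume $i=j=0$. We
first let $\beta$ act on nearby cycles with auxiliary coefficients. Let $V$ be
a scheme over $T$, let $v\in V(k')$ lie above $w$, and let
$\R\in\Dc(V_{\bar\eta},\Lambda)$. Put
\[
\Pi(\R,\G)=\Psi_{V\times X}(\R\otimes\G^\phi),\qquad
\Pi_v(\R,\G)=\mathcal H^0\Pi(\R,\G)_{(v,x)}.
\]
The pairing $\G\otimes D\G\to K_X$ defines a correspondence
\begin{equation}\label{eq:act}
(V\times X,\R\otimes\G^\phi)\otimes(G\times W,\HH(\G,\G')^{\tilde\phi})
\longrightarrow(V\times X,\R\otimes\G'^\phi)
\end{equation}
with support $V\times_{\A^1}G$. This scheme maps to the two copies of
$V\times X$ through the first and the second projection $G\to X$, and to
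$G\times W$ through $V\to W$. On the special fiber $V_0\times TX$, both maps to
$V_0\times X$ are $1\times e$. By \eqref{eq:PsiG}, the projection formula and
proper base change, the nearby cycles of \eqref{eq:act} form a morphism
\[
\Pi(\R,\G)\otimes\muhom(\G,\G')|_{V_0\times X}\longrightarrow\Pi(\R,\G').
\]
Thus $\beta$ induces $\beta_\R\colon\Pi_v(\R,\G)\to\Pi_v(\R,\G')$. This map is
functorial in $\R$ and commutes with pull-back along morphisms
$(V',v')\to(V,v)$ over $T$, since \eqref{eq:act} does. We use it in two cases.

(a) Take $V=X\times T$, $v=\omega$ and $\R_1=(D\F)^{-\phi}$. Then
$\Pi(\R_1,\G)=\Psi(\HH(\F,\G)^{\tilde\phi})$, and we claim that
\begin{equation}\label{eq:casea}
\beta_{\R_1}(\theta_\phi(\alpha))=\theta_\phi(\beta\circ\alpha).
\end{equation}
The left side is obtained by applying $\Psi$ to the composite of $q\otimes1$
with \eqref{eq:act}. The right side is obtained by applying $\Psi$ to
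\eqref{eq:comp}, twisted by $\LL(\tilde\phi/u)$ over $W$, followed by $q$. Both
are correspondences
\[
(G\times W,\HH(\F,\G)^{\tilde\phi})\otimes(G\times W,\HH(\G,\G')^{\tilde\phi})
\to(X\times X\times T,\HH(\F,\G')^{\tilde\phi})
\]
with support $G^{(2)}\times W$. On the generic fiber, both are the pairing of
$\G$ with $D\G$ in the middle variable. So \eqref{eq:casea} follows from
Proposition \ref{pr:LZ}.1.

(b) Let $V$ run through the \'etale neighborhoods of $w$ in $T$. Objects and
morphisms of $\Dl(B,\Lambda)$ descend to some $V_{\bar\eta}$. For
$\R\in\Dl(B,\Lambda)$, the projection formula gives
\[
\Pi_w(\R,\G)={\rm H}^0(B,\R\otimes\M(\G))=\Hom_B(\R^\vee,\M(\G)).
\]
By Yoneda's lemma, there is a morphism $a(\beta)\colon\M(\G)\to\M(\G')$ such
that $\beta_\R=1\otimes a(\beta)$ for all such $\R$.

The adjunction morphism $h^*\M'(\F)\to\R_1$ is defined on the geometric generic
fiber of an \'etale neighborhood of $\omega$ in $X\times T$. The composite
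\[
\Pi_w(\M'(\F),\G)\to\Pi_\omega(h^*\M'(\F),\G)\to\Pi_\omega(\R_1,\G)
\]
is the isomorphism induced by \eqref{eq:kunneth}, and it commutes with the
action of $\beta$. So (a) and (b) give
$\Theta'(\beta\circ\alpha)=(1\otimes a(\beta))\Theta'(\alpha)$, that is,
$\Theta(\beta\circ\alpha)=a(\beta)\circ\Theta(\alpha)$. The morphism $a(\beta)$
does not depend on $\F$. Taking $\F=\G$ and $\alpha=1$, we find
$a(\beta)=\Theta(\beta)$. This proves 3.
\end{proof}

\subsection{Generic charts and supports}\label{ss:generic}

Fix an \'etale morphism $(x_1,\dots,x_n)\colon X\to\A^n$. Let $Q$ be the affine
space of polynomials in $x_1,\dots,x_n$ of degree at most $2n+1$. For $f\in Q$,
write $\rho_f$ for the projection of Definition \ref{df:chart}.

\begin{lemma}\label{lm:generic}
Let $C\subseteq T^*X$ be closed of dimension at most $n$. There is a dense open
subset $U\subseteq Q$ such that $\rho_f\colon C_{k'}\to W_{k'}$ is quasi-finite
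for every geometric point $f\in U(k')$.
\end{lemma}

\begin{proof}
The differentials of $f\in Q$ at $n+1$ distinct points $a_0,\dots,a_n$ of
$\A^n$ can be prescribed arbitrarily. To see this, fix $j$ and multiply an
arbitrary affine function by $\prod_{i\neq j}l_i^2$, where $l_i$ is an affine
function vanishing at $a_i$ but not at $a_j$.

Let $J\subseteq C^{n+1}\times W\times Q$ consist of the $(c_0,\dots,c_n,w,f)$
such that the $c_j$ have distinct images in $\A^n$ and $\rho_f(c_j)=w$ for all
$j$. By the previous paragraph, the non-empty fibers of
$J\to C^{n+1}\times W$ have codimension $n(n+1)$ in $Q$. Hence
$\dim J\leq\dim Q+n$, and $\dim J_f\leq n$ for $f$ in a dense open subset $U$.

Suppose that $\rho_f|_C$ has a fiber $F$ of positive dimension. The map
$F\to X$ is injective, so $F\to\A^n$ is quasi-finite. The tuples in $F^{n+1}$
with distinct images in $\A^n$ then give $\dim J_f\geq n+1$, and
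$f\notin U$.
\end{proof}

Let $k_1$ be an algebraic closure of the function field of $Q$, and
$f\in Q(k_1)$ the generic polynomial. We call the resulting chart on $X_{k_1}$
the \emph{generic chart}. We have $\dim SS(\F)\leq n$ by
\cite[Theorem 1.3]{Be}. So the lemma shows that the generic chart is adapted at
all points to every complex defined over $k$, on $X$ or on any scheme \'etale
over $X$. For finitely many complexes, the lemma also provides a chart over $k$
adapted to them at all points.

\begin{corollary}\label{cor:support}
Let $\F,\G\in\Dc(X,\Lambda)$ and let $\omega$ be a geometric point of $T^*X$.

{\rm 1.} If $\omega\notin SS(\F)\cap SS(\G)$, then $\muhom(\F,\G)_\omega=0$.

{\rm 2.} The germ $1\in\mathcal H^0\muhom(\F,\F)_\omega$ is non-zero if and
only if $\omega\in SS(\F)$.
\end{corollary}

\begin{proof}
The question is local on $X$, so we can choose a chart adapted to $\F$ and
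$\G$. By Lemma \ref{lm:rank}.3, we have $\M(\F)=0$ if and only if
$\omega\notin SS(\F)$, and likewise for $\G$. Both assertions follow from
Theorem \ref{thm:comparison}.
\end{proof}

\begin{corollary}\label{cor:germs}
Let $x$ be a closed point and $\omega=0\in T^*_xX$. For the generic chart, the
functor $\M\colon\Dc(X_{(x)},\Lambda)\to\Dl(B,\Lambda)$ is fully faithful.
\end{corollary}

\begin{proof}
Objects and morphisms on $X_{(x)}$ descend to an \'etale neighborhood of $x$,
which we may take to be $X$. The restriction of $\mu(\KK)$ to the zero section
is $e_!\Psi_G(\KK)$. The canonical morphisms
\[
\delta^!\KK\to0^!\Psi_G(\KK)\to e_!\Psi_G(\KK)
\]
are isomorphisms, the first by \cite[Proposition 2.3.7]{SXY} and the second
because $\Psi_G(\KK)$ is monodromic \cite{Ve}. Hence
$\cHom(\F,\G)_x\to\muhom(\F,\G)_\omega$ is an isomorphism. It sends a morphism
$a\colon\F\to\G$ to the image of $1$ under $\muhom(\F,a)$. By functoriality and
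Theorem \ref{thm:comparison}.1, $\Theta$ sends this class to $\M(a)$.
\end{proof}

\section{Characteristic cycles and traces}\label{s:trace}

\subsection{The trace formulas}

Let $\Omega\to T^*X$ be \'etale, and let $C\subseteq\Omega$ be the inverse image
of $SS(\F)$. By semi-purity \cite[Cycle, 2.2.8]{SGA45}, the cycle class map is
an isomorphism $Z_n(C)\otimes\Lambda\to{\rm H}^0_C(\Omega,K_X)$. By Corollary
\ref{cor:support}, the complex $\muhom(\F,\F)|_\Omega$ is supported on $C$.

\begin{definition}
For $\alpha\in{\rm H}^0(\Omega,\muhom(\F,\F))$, let
$CC_\mu(\alpha)\in Z_n(C)\otimes\Lambda$ be the cycle whose class is
$\ev(\alpha)\in{\rm H}^0_C(\Omega,K_X)$.
\end{definition}

For $\Omega=T^*X$, the class of $CC_\mu(1)$ is $CC_\mu(\F)$ of
\cite[Definition 4.1.2]{SXY}. If $\N$ is a complex on $X$ supported on a closed
subset $Z$, the characteristic class $C(\N,a)$ of an endomorphism $a$ is its
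image under
\[
{\rm tr}\colon{\rm H}^0_Z(X,\cHom(\N,\N))\longrightarrow{\rm H}^0_Z(X,K_X).
\]
When $Z$ is a closed point $x$, it equals $\Tr(a,\N_x)\cdot\cl[x]$, by the
compatibility of characteristic classes with proper direct image
\cite[III, Th\'eor\`eme 4.4]{SGA5}.

\begin{theorem}\label{thm:trace}
Let $f$ be any function on $X$, let $\sigma\colon X\to\Omega$ be a lifting of
$df$, and put $Z=(df)^{-1}SS(\F)$. For
$\alpha\in{\rm H}^0(\Omega,\muhom(\F,\F))$, we have
\begin{equation}\label{eq:trace}
C\bigl(N_f(\F),r_f(\sigma^*\alpha)\bigr)=\cl\bigl(\sigma^!CC_\mu(\alpha)\bigr)
\quad\text{in }{\rm H}^0_Z(X,K_X),
\end{equation}
where $\sigma^!$ is the refined Gysin pull-back.
\end{theorem}

\begin{proof}
The complex $N_f(\F)$ is supported on $Z$ by Proposition \ref{pr:M}.1, and so
is $(df)^*\muhom(\F,\F)$. Apply ${\rm H}^0_Z(X,-)$ to the equality
${\rm tr}\circ r_f=(df)^*\ev$ of Proposition \ref{pr:action}, and evaluate at
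$\sigma^*\alpha$. We obtain
$C(N_f(\F),r_f(\sigma^*\alpha))=\sigma^*\cl CC_\mu(\alpha)$. The cycle class
map commutes with refined Gysin pull-back, which gives \eqref{eq:trace}.
\end{proof}

The trace of an endomorphism of an object of $\Dl(B,\Lambda)$ is its trace on
the stalk at $b$.

\begin{theorem}\label{thm:isolated}
Let $\omega$ be a geometric point of $T^*X$, and fix a chart adapted to $\F$ at
$\omega$. With the notation of Definition \ref{df:M}, we have
\[
\rank\M(\F)=(CC(\F),dg)_\omega,\qquad
\Tr\Theta(\alpha)=(CC_\mu(\alpha),dg)_\omega
\]
for every $\alpha\in\mathcal H^0\muhom(\F,\F)_\omega$.
\end{theorem}

\begin{proof}
The first equality is Lemma \ref{lm:rank}.1. For the second, represent $\alpha$
on an \'etale neighborhood $\Omega$ of $\omega$ and extend the base field to
$k'$. After replacing $X$ by an \'etale neighborhood of $x$, the section $dg$
lifts to $\Omega$ through the given point, and $Z\subseteq\{x\}$. Then
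\eqref{eq:trace} reads
$\Tr(r_g(\alpha),N_g(\F)_x)=(CC_\mu(\alpha),dg)_\omega$. The left side is
$\Tr\Theta(\alpha)$ by Theorem \ref{thm:comparison}.2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for finite coefficients]
Shrink $X$ so that it has \'etale coordinates. Apply Definition \ref{df:M} over
$k_1$ to the generic chart and to $\omega$. This chart is adapted to every
complex defined over $k$. Assertion 1 is Theorem \ref{thm:comparison}.
Assertions 2 and 3 follow from Lemma \ref{lm:rank}.3 and Theorem
\ref{thm:isolated}. For 4, the complexes $\M(\F)$ and $\M(\G)$ lie in degree
$0$ by Lemma \ref{lm:rank}.2. The cohomology of a finite local system on $B$ is
that of $\pi_1(B)$, since every connected affine $\mathbf F_p$-scheme is a
$K(\pi,1)$ by Achinger's theorem \cite{Ach}.

Finally, suppose $p\neq2$. In the given coordinates, the tangent space at
$\omega$ to the graph of $dg$ is the graph of the Hessian $A$ of $f$ at $x$,
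which is a symmetric matrix generic over $k$. For a non-zero vector
$(v,\zeta)$, the condition $Av=\zeta$ on a symmetric matrix is impossible if
$v=0$ and has codimension $n$ otherwise. Let $C$ be an $n$-dimensional
subvariety through $\omega$ of an \'etale neighborhood, defined over $k$. Its
projectivized tangent cone at $\omega$ has dimension $n-1$, so the graph of $A$
meets the tangent cone only at $0$. Therefore $(C,dg)_\omega$ is the
multiplicity of $C$ at $\omega$ \cite[Corollary 12.4]{Fu}.
\end{proof}

\subsection{Characteristic cycles}

Let $C\subseteq T^*X$ be an irreducible closed subset of dimension $n$, with
geometric generic point $\omega$. After shrinking $X$, Lemma \ref{lm:generic}
gives a chart over $k$ for which $\rho|_C$ is quasi-finite. This chart is
adapted at $\omega$ to every $\F$, because near $\omega$ the set $SS(\F)$ is
either $C$ or empty. Let $d$ be the inseparable degree of $C\to W$. It is a
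power of $p$, hence a unit in $\Lambda$. For a cycle $A$ defined near $\omega$,
write $m_\omega(A)$ for its coefficient at $\omega$.

\begin{corollary}\label{cor:generic}
{\rm 1.} For $\alpha\in\mathcal H^0\muhom(\F,\F)_\omega$, we have
\[
d\cdot m_\omega(CC(\F))=\rank\M(\F),\qquad
d\cdot m_\omega(CC_\mu(\alpha))=\Tr\Theta(\alpha).
\]
In particular, $CC_\mu(1)=CC(\F)\otimes1$.

{\rm 2.} If $\Lambda$ is a field, the pairing
\[
\mathcal H^0\muhom(\F,\G)_\omega\times\mathcal H^0\muhom(\G,\F)_\omega
\to\Lambda,\qquad(\alpha,\beta)\mapsto m_\omega(CC_\mu(\beta\circ\alpha))
\]
is perfect.
\end{corollary}

\begin{proof}
1. The point $w$ lies above the generic point of $W$, and $(C,dg)_\omega$ is the
length at $\omega$ of the geometric generic fiber of $C\to W$. This length is
$d$. Now apply Theorem \ref{thm:isolated}. For the last assertion, take
$\alpha=1$ and let $C$ run through the components of $SS(\F)$.

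2. The scheme $T_{(w)}$ is a strictly henselian trait with uniformizer $u$. So
$B$ is the spectrum of a field containing the maximal tame extension of its
function field, and $\pi=\pi_1(B)$ is a pro-$p$ group. Hence
$\mathcal H^0\muhom(\F,\G)_\omega$ is the space of $\pi$-invariants in
$\Hom_{D(\Lambda)}(\M(\F)_b,\M(\G)_b)$, and similarly with $\F$ and $\G$
exchanged. The trace pairing between these two Hom spaces is perfect and
$\pi$-invariant. It stays perfect on invariants, as $p$ is invertible in
$\Lambda$. We conclude by 1 and Theorem \ref{thm:comparison}.3.
\end{proof}

The isomorphism class of $\M(\F)$ at one covector also controls the integral
characteristic cycle nearby.

\begin{corollary}
In the situation of Theorem \ref{thm:main}, suppose $\M(\F)\simeq\M(\G)$. Then
$CC(\F)=CC(\G)$ as integral cycles near $\omega$. For every function $f$ with
$df(x)=\omega$, the complexes $N_f(\F)$ and $N_f(\G)$ are isomorphic on an
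\'etale neighborhood of $x$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}.1, there are mutually inverse sections of
$\muhom(\F,\G)$ and $\muhom(\G,\F)$ on an \'etale neighborhood of $\omega$.
Applying $r_f$ gives the second assertion. For the first, take a component of
$SS(\F)\cup SS(\G)$ through $\omega$. By Theorem \ref{thm:comparison}, these
sections identify the locally constant complexes attached to $\F$ and $\G$ at
its generic point. The ranks are equal, and Corollary \ref{cor:generic}.1
applies.
\end{proof}

\subsection{Sheaves on curves}

Let $\Lambda$ be a field. Let $X$ be a curve with an \'etale coordinate $t$
vanishing at a closed point $x$. For a perverse sheaf $\F$, the vanishing
cycles $V_\F=\Phi_x(\F,t)[-1]$ form a representation of the inertia group at
$x$.

\begin{proposition}\label{pr:curve}
Let $\F,\G$ be perverse sheaves and $\omega$ a geometric generic point of
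$T^*_xX$. Let $P$ be the wild inertia group acting on the local Fourier
transforms. Then
\[
\muhom(\F,\G)_\omega\simeq\Hom_P(\mathfrak F(V_\F),\mathfrak F(V_\G)).
\]
For $\F=\G$, the coefficient $m_\omega(CC_\mu(\alpha))$ is the trace of $\alpha$
on $\mathfrak F(V_\F)$.
\end{proposition}

\begin{proof}
Use the chart given by $t$ and $f=0$, for which $d=1$. We have $\phi/u=t/u'$
with $u'=u/\xi$. By base change and \eqref{eq:laumon}, $\M(\F)$ is the
pull-back of $\mathfrak F(V_\F)$ by $u'$. Let $K$ and $K'$ be the fraction
fields of the henselizations of $k[u]$ and $k[u']$ at $0$, and let $L$ be the
function field of $T_{(w)}$. Write ${\rm t}$ for maximal tame extensions. We
have $L^{\rm t}=LK^{\rm t}=LK'^{\rm t}$, and $B$ is the spectrum of the field
$L\otimes_KK^{\rm sep}$. So $\pi$ maps into
$P={\rm Gal}(K'^{\rm sep}/K'^{\rm t})$, and it suffices to prove that this map
is onto.

If it is not, some non-trivial character $P\to\mathbf F_p$ vanishes on $\pi$.
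It is the Artin--Schreier character of a non-zero finite sum
$\sum a_ju'^{-j}$, with $a_j\in k$ and positive exponents
$j\in\mathbf Z_{(p)}^\times$. Over $L^{\rm t}$ it factors through
${\rm Gal}(K^{\rm sep}/K^{\rm t})$, so it is also defined by a sum
$\sum b_ju^{-j}$ of the same form. The difference
$\sum(a_j\xi^j-b_j)u^{-j}$ equals $z^p-z$ for some $z\in L^{\rm t}$. It is
non-zero since $\xi^j\notin k$, and its valuation is negative and lies in
$\mathbf Z_{(p)}^\times$. But a negative valuation of $z^p-z$ lies in
$p\mathbf Z_{(p)}$, a contradiction.
\end{proof}

\begin{example}\label{ex:AS}
Let $X=\A^1$, $x=0$, and $\G_m=j_!\LL(t^{-m})[1]$ with $m>0$ prime to $p$. The
$\ell$-adic lift of $\mathfrak F(V_{\G_m})$ is irreducible of rank $m+1$ and
Swan conductor $m$. Hence $\mathfrak F(V_{\G_m})$ has the single slope
$m/(m+1)$.

1. Let $\F$ be the skyscraper sheaf at $0$. Then $\mathfrak F(V_\F)$ is tame,
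so $\muhom(\F,\G_m)_\omega=0$. Yet $\omega\in SS(\F)\cap SS(\G_m)$.

2. Let $m=p^s-1$. Over any finite extension of $\Lambda$, a
$P$-subrepresentation of $\mathfrak F(V_{\G_m})$ of dimension $r$ is stable
under the Galois group of a tame extension of some degree $N$. Its Swan
conductor there is $rNm/p^s$, which must be an integer, so $p^s$ divides $r$.
Thus $\mathfrak F(V_{\G_m})$ is absolutely irreducible on $P$. We get
$\muhom(\G_m,\G_m)_\omega=\Lambda$, and $\ev$ is multiplication by $p^s$. This
algebra with its trace therefore remembers the multiplicity $p^s$ only as an
element of $\Lambda$, whereas the rank of $\M(\G_m)$ gives the integer.
\end{example}

\subsection{Local systems for \texorpdfstring{$\ell$}{l}-adic coefficients}
\label{ss:adic}

Let $E$ be a finite extension of $\mathbf Q_\ell$, with ring of integers
$\mathcal O$ and uniformizer $\varpi$, and suppose that $\psi$ takes values in
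$\mathcal O^\times$. Every $\F\in D^b_c(X,E)$ has an integral model whose
reductions $\F_m$ modulo $\varpi^m$ satisfy $SS(\F_m)=SS(\F)$, and by
definition $CC(\F)=CC(\F_1)$. The set $SS(\F)$ is the union of the
$SS({}^p{\rm H}^i\F)$, and for perverse $\F$ the model can be chosen with
$\F_1$ perverse. For these facts, see \cite[Theorem 1.5]{Ba} and
\cite[Section 4.9]{SXY}.

\begin{theorem}\label{thm:adic}
Theorems \ref{thm:main} and \ref{thm:main2} hold for $D^b_c(X,E)$, with lisse
$E$-complexes on $B$ and continuous cohomology.
\end{theorem}

\begin{proof}
Use the generic chart. By Proposition \ref{pr:known}.2, the functor $\M$
commutes with reduction of coefficients. So the $\M(\F_m)$ define a lisse
$\mathcal O$-complex, and inverting $\varpi$ gives $\M(\F)$. The morphisms
$\Theta$ and $r_f$ are built from base change morphisms, cup products, $\coev$
and $\ev$, and hence also commute with reduction. The groups
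\[
\Ext^i_B(\M(\F_m),\M(\G_m))\simeq\mathcal H^i\muhom(\F_m,\G_m)_\omega
\]
are finite, as are the cohomology groups in Theorem \ref{thm:trace}. Thus no
$\varprojlim^1$ terms occur. Taking the limit over $m$ and inverting $\varpi$
gives \eqref{eq:main} with its compatibilities, together with the rank and
trace formulas.

If $\F$ is perverse, choose the model with $\F_1$ perverse. Then each
$\M(\F_m)$ is a locally free sheaf in degree $0$, which gives assertion 4 of
Theorem \ref{thm:main} in the limit. Its rank is positive exactly when
$\omega\in SS(\F_1)=SS(\F)$. For general $\F$, the non-vanishing criterion
follows from $\mathcal H^i\M(\F)=\M({}^p{\rm H}^i\F)$.
\end{proof}

\end{document}
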